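\documentclass[12pt]{amsart}

\usepackage{amsthm, amssymb, fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The Waring--Goldbach problem with one linear summand]{On the Waring--Goldbach problem\\ with one linear summand}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P32, 11L20, 11P05, 11P55.}

\begin{abstract}
We prove that every large integer is the sum of one prime and $O(k)$ $k$-th powers of primes. This removes a factor $\log k$ from the number of summands supplied by the classical theory of the Waring--Goldbach problem. The corresponding local--global principle for a prime and mixed powers of primes holds as soon as the sum of the reciprocals of the exponents exceeds an absolute constant.
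\end{abstract}
\maketitle

\section{Introduction}
Chow and Dietmann \cite{CD} have recently shown that $O(k)$ summands suffice in Waring's problem for $k$-th powers. Their argument, like its refinement by Davidson \cite{Dvs}, relies on variables with many prime factors. In this paper we obtain a linear bound in a problem where every variable is prime. We begin with the standard notation. Given a natural number $k$ and a prime $p$, let $p^\theta$ be the exact power of $p$ dividing $k$. Put $\gamma(k,p)=\theta+2$ if $p=2$ and $\theta>0$, put $\gamma(k,p)=\theta+1$ in all other cases, and write
\[
K(k)=\prod_{(p-1)|k}p^{\gamma(k,p)}.
\]
The Waring--Goldbach problem concerns the smallest number $s=H(k)$ for which all large integers $n\equiv s\pmod{K(k)}$ are sums of $s$ $k$-th powers of primes. Hua \cite{Hua} proved that $H(k)\le(4+o(1))k\log k$, and Kumchev and Wooley \cite{KW16,KW17} sharpened this, for large $k$, to
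\[
H(k)\le (4k-2)\log k-(2\log 2-1)k-3.
\]

We have not been able to remove the logarithm from the bound for $H(k)$ itself. We remove it at the price of one linear summand. Let $H_1(k)$ be the smallest $s$ for which all large integers $n$ with $(n-s,K(k))=1$ have a representation
\begin{equation}\label{1.1}
n=p_0+p_1^k+\dots+p_s^k
\end{equation}
in primes. By taking for $p_0$ the least prime congruent to $n-s$ modulo $K(k)$, one sees that $H_1(k)\le H(k)\ll k\log k$. We know of no earlier bound of smaller order. The closest result is that of Br\"udern and Wooley \cite{BW}, who used smooth numbers to solve \eqref{1.1} with $s\ge 2.135k+4$ when $p_1,\dots,p_s$ are replaced by arbitrary natural numbers.

\begin{theorem}\label{th1}
There is an absolute constant $C$ such that $H_1(k)\le Ck$ for all $k$. Moreover, whenever $0<\kappa\le1$, every sufficiently large integer $n$ is the sum of at most $Ck\log(2/\kappa)$ $k$-th powers of primes and one prime not exceeding $n^\kappa$.
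\end{theorem}

The order $k$ is the natural limit of the circle method for \eqref{1.1}, since even square-root cancellation in all of the exponential sums is insufficient when $s<k$.

The exponents need not be equal. Given natural numbers $k_1\le k_2\le\dots\le k_s$, we call $n$ \emph{admissible} if, for every modulus $q$, the congruence $x_1^{k_1}+\dots+x_s^{k_s}\equiv n\pmod q$ has a solution with $(x_1\cdots x_s,q)=1$.

\begin{theorem}\label{th2}
There is an absolute constant $C_0$ with the following property. Suppose that $k_1\le k_2\le \dots\le k_s$ are natural numbers satisfying one of the conditions
\begin{enumerate}
\item[(a)] $k_1=1$ and $k_1^{-1}+\dots+k_s^{-1}\ge C_0$;
\item[(b)] $k_1\ge2$ and $k_1^{-1}+\dots+k_s^{-1}\ge 6\log k_2+4$.
\end{enumerate}
Then every sufficiently large admissible integer is of the form $p_1^{k_1}+\dots+p_s^{k_s}$.
\end{theorem}

Qualitative results for sequences of exponents with divergent reciprocal sum go back to Fre\u\i man and Scourfield \cite{Sco} for integer variables, and to Thanigasalam \cite{Tha} for primes. For integer variables, Davidson \cite{Dvs} has now shown that a reciprocal sum of $6.873$ suffices. Part (a) gives an absolute threshold for primes in the presence of a linear term. Part (b) comes from the same argument with only classical input, and shows that in general the logarithm need involve only the second smallest exponent. The constants $C$ and $C_0$ are effectively computable.

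We now describe the proof. For any fixed $\tau>0$, one obtains $N^{1-\tau}$ distinct sums of size $N$ from $O(k)$ $k$-th powers of primes in diminishing ranges. The logarithm in \cite{Hua,KW17} is the cost of reducing $\tau$ to about $k^{-2}$, a loss that estimates of Weyl type can absorb. A linear summand saves a fixed power of $N$ away from the rationals of small denominator. Near $a/q$, however, Vinogradov's estimate saves only $q^{1/2}$, whereas a saving of $q$ is required for all $q$ up to a power of $N$ independent of $k$. A zero-free half-plane for the Dirichlet $L$-functions would supply it. We use no such input. Instead we attach complex weights to the linear variable, chosen so that the contributions of the zeros cancel. The weights are related to the damping function in Green's work \cite{Gre} on shifted primes, which is also built from products of terms indexed by zeros. As there, and as in the work of Gallagher \cite{Gal} and of Montgomery and Vaughan \cite{MV}, the analytic input is a log-free zero-density estimate.

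Pointwise and mean value estimates for exponential sums are collected in \S2, and the weights are constructed in \S3. In \S4 we apply the circle method and deduce both theorems.

The letter $p$, with or without a subscript, always denotes a prime, and $e(x)=\exp(2\pi{\rm i}x)$. Statements involving $\eps$ are asserted for all $\eps>0$. Implied constants, and the meaning of ``sufficiently large'', may depend on $\eps$, on $\kappa$ and on the exponents. We identify $[0,1)$ with $\mathbb R/\mathbb Z$.

\section{Auxiliary estimates for exponential sums}
When $N\ge1$, define the height of a real number $\alpha$ by
\[
h(\alpha;N)=\min\{q+N|q\alpha-a|:\ q\in\mathbb N,\ a\in\mathbb Z\}.
\]
The minimum is attained with $(a,q)=1$, and Dirichlet's approximation theorem shows that $1\le h(\alpha;N)\le2N^{1/2}$. The set on which $h(\alpha;N)\le Q$ is covered by the arcs
\begin{equation}\label{2.1}
|\alpha-a/q|\le Q/(qN)\qquad(1\le a\le q\le Q),
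\end{equation}
and so has measure at most $2Q^2/N$. Our first two lemmata restate known estimates in terms of the height. In both, $X$ is a large real number.

\begin{lemma}\label{lem2.1}
Write $h=h(\alpha;X)$. Then, uniformly for $X\le Y\le2X$, one has
\[
\sum_{X<p\le Y}(\log p)e(\alpha p)\ll X(\log X)^4\bigl(h^{-1/2}+X^{-1/5}\bigr).
\]
\end{lemma}

\begin{proof}
There are coprime $a$ and $q$ with $1\le q\le2X/h$ and $|q\alpha-a|\le h/(2X)$. The definition of $h$ forces $q\ge h/2$. Since $|\alpha-a/q|\le q^{-2}$, Vinogradov's estimate \cite[Theorem 3.1]{Vau} bounds the sum by $O((\log X)^4(Xq^{-1/2}+X^{4/5}+X^{1/2}q^{1/2}))$, and the lemma follows.
\end{proof}

Next put
\[
g_k(\alpha;X)=\sum_{X<p\le2X}e(\alpha p^k),
\]
and write $\omega_1=1/5$ and $\omega_k=1/(3k^2)$ for $k\ge2$.

\begin{lemma}\label{lem2.2}
Let $k\ge1$ and write $h=h(\alpha;X^k)$. Then
\begin{equation}\label{2.2}
g_k(\alpha;X)\ll X^{1+\eps}\bigl(h^{-1/2}+X^{-\omega_k}\bigr).
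\end{equation}
Furthermore, there is a number $c>0$, depending at most on $k$, such that
\begin{equation}\label{2.3}
g_k(\alpha;X)\ll X(\log X)^ch^{-9/20}\qquad\text{whenever $h\le X^{1/5}$.}
\end{equation}
\end{lemma}

\begin{proof}
For $k=1$, both claims follow from Lemma \ref{lem2.1} by partial summation. For $k\ge2$, it is known that either $g_k(\alpha;X)\ll X^{1-\omega+\eps}$, or else
\[
g_k(\alpha;X)\ll X^{1+\eps}(q+X^k|q\alpha-a|)^{-1/2}
\]
for some $q\in\mathbb N$ and $a\in\mathbb Z$. Here one may take $\omega=1/8$ for $k=2$ and $\omega=1/14$ for $k=3$, by \cite[Theorem 3]{Kum}, and $\omega=1/(3k(k-1))$ for $k\ge4$, by \cite[Lemma 2.2]{KW17}. This gives \eqref{2.2}. Also, by \cite[Theorem 2]{Kum}, if $(a,q)=1$, $1\le q\le Q\le X$ and $|q\alpha-a|<QX^{-k}$, then
\[
g_k(\alpha;X)\ll Q^{1/2}X^{11/20+\eps}+\frac{q^\eps X(\log X)^c}{(q+X^k|q\alpha-a|)^{1/2}}.
\]
We obtain \eqref{2.3} by taking $Q=h$ and using the pair $a,q$ that defines the height.
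\end{proof}

The mean value estimate that we need is a form of Br\"udern's pruning lemma \cite{Bru}.

\begin{lemma}\label{lem2.3}
Let $\cB$ be a set of $B$ integers in $[1,N]$, and put $F(\alpha)=\sum_{u\in\cB}e(\alpha u)$. Then
\[
\int_0^1\frac{|F(\alpha)|^2}{h(\alpha;N)}\dd\alpha\ll N^{\eps-1}\bigl(B^2+N^{1/2}B\bigr).
\]
\end{lemma}

\begin{proof}
Let $D(q)$ be the number of pairs $u,u'\in\cB$ with $u\equiv u'\pmod q$. By orthogonality, one has $\sum_{a=1}^q|F(a/q+\beta)|^2\le qD(q)$ for every real $\beta$. Hence the integral of $|F|^2$ over the arcs \eqref{2.1} is at most
\[
\frac{2Q}N\sum_{q\le Q}D(q)\ll\frac QN\bigl(QB+N^\eps B^2\bigr),
\]
where the divisor bound has been applied to the pairs with $u\ne u'$. Now divide by $Q$, and sum over the powers of two with $1\le Q\le4N^{1/2}$.
\end{proof}

The sets to which this is applied come from the classical method of diminishing ranges.

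\begin{lemma}\label{lem2.4}
Fix natural numbers $M,l_1,\dots,l_t$ and integers $x_1,\dots,x_t$ coprime to $M$, and put $\Theta=\prod_{i=1}^t(1-1/l_i)$. When $Y$ is large, there are $\gg_M Y^{1-\Theta-\eps}$ integers not exceeding $Y$ of the form $p_1^{l_1}+\dots+p_t^{l_t}$ with $p_i\equiv x_i\pmod M$ for all $i$.
\end{lemma}

\begin{proof}
If some $l_i$ equals $1$, it suffices to vary $p_i$ and fix the other primes. Otherwise we argue by induction on $t$, the case $t=0$ being trivial. Write $l=l_1$, $Z=(Y/2)^{1/l}$ and $Y'=\frac12(Z/2)^{l-1}$. There are $\gg Z/\log Z$ primes $p_1\equiv x_1\pmod M$ in $(Z/2,Z]$, and their $l$-th powers differ from one another by more than $Y'$. By the inductive hypothesis, the remaining variables produce $\gg(Y')^{1-\Theta'-\eps}$ integers $u\in[0,Y']$, where $\Theta=(1-1/l)\Theta'$. The sums $p_1^l+u$ are distinct and do not exceed $Y$. Since $1/l+(1-1/l)(1-\Theta')=1-\Theta$, the induction is complete.
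\end{proof}

\section{A weighted exponential sum over primes}
In this section $X$ is large, $\delta$ is a small positive absolute constant, and
\[
R=X^\delta,\qquad T=R^{10},\qquad \cL=\log X.
\]
Let $\cZ$ be the list of pairs $(\chi,\rho)$ in which $\chi$ is a primitive Dirichlet character of conductor at most $T$, the trivial character included, and $\rho$ is a zero of $L(s,\chi)$ with $0<\re\rho<1$ and $|\im\rho|\le T$. A multiple zero gives rise to the corresponding number of distinct members of $\cZ$. By \cite[Chapter 16]{Dav}, the list has $O(T^3\log T)$ members.

We use the following facts, in which $c_1,c_2,c_3$ are effective positive absolute constants and $c_1\le1$. At most one member of $\cZ$ has $\re\rho>1-c_1/\log T$. If it exists, it is called exceptional, and its zero $\rho_0$ is real. We then put $\nu=(1-\rho_0)\log T$, and otherwise we put $\nu=1$. By Siegel's theorem \cite[Chapter 21]{Dav}, one has
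\begin{equation}\label{3.1}
X^{-\eps}\ll\nu\le1.
\end{equation}
Finally, when $\frac12\le\sigma\le1$, the number of non-exceptional members of $\cZ$ with $\re\rho\ge\sigma$ is at most
\begin{equation}\label{3.2}
c_3\nu T^{c_2(1-\sigma)}.
\end{equation}
The first and last of these facts may be found in \cite[\S6]{Bom}, the last being Th\'eor\`eme 14.

\begin{lemma}\label{lem3.1}
There is an effective absolute constant $\delta$, with $0<\delta\le1/200$, such that for all large $X$ one has
\[
\sum_{(\chi,\rho)\in\cZ}X^{\re\rho-1}\le1-\nu/8.
\]
\end{lemma}

\begin{proof}
The zeros with $\re\rho<\frac12$ contribute $O(T^3\cL X^{-1/2})$, which is at most $\nu/8$ by \eqref{3.1}. Group the other non-exceptional zeros according to the integer $j\ge1$ for which $jc_1\le(1-\re\rho)\log T<(j+1)c_1$. By \eqref{3.2}, their contribution is at most
\[
c_3\nu\sum_{j\ge1}\exp\Bigl(c_1c_2(j+1)-\frac{c_1j}{10\delta}\Bigr)\le\nu/4,
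\]
provided that $\delta$ is small enough. An exceptional zero contributes $X^{\rho_0-1}\le e^{-\nu}\le1-\nu/2$. The lemma follows on adding these three bounds.
\end{proof}

We fix this value of $\delta$ for the rest of the paper. The explicit formula suggests that the weight $\log p$ on the primes behaves like its expected value multiplied by $1-\sum\overline\chi(p)p^{\rho-1}$, and Lemma \ref{lem3.1} allows this factor to be inverted by a geometric series. The full series involves characters of unbounded conductor, so we stop each of its branches as soon as the conductor or the frequency exceeds $R$. The terms left over need not be small, but they have small correlation with every additive character.

\begin{lemma}\label{lem3.2}
For each large $X$ there are complex numbers $w(p)$ $(X<p\le2X)$ such that the sum
\[
W(\alpha;X)=\sum_{X<p\le2X}w(p)e(\alpha p)
\]
has the following properties. If $\alpha=a/q+\beta$, with $(a,q)=1$ and $q(1+X|\beta|)\le X^{5\delta}$, then
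\begin{equation}\label{3.3}
W(\alpha;X)=\frac{\mu(q)}{\varphi(q)}\int_X^{2X}e(\beta t)\dd t+O(X^{1-\delta/2+\eps}).
\end{equation}
Moreover, for all real $\alpha$ one has
\begin{equation}\label{3.4}
W(\alpha;X)\ll\frac{X\log X}{h(\alpha;X)}+X^{1-\delta/2+\eps}.
\end{equation}
\end{lemma}

\begin{proof}
We write $\psi^*$ for the primitive character that induces $\psi$, and put $E(\psi)=1$ or $0$ according as $\psi$ is principal or not. By a \emph{word} we mean a finite sequence $\bu=((\chi_1,\rho_1),\dots,(\chi_j,\rho_j))$ of members of $\cZ$, possibly empty. To such a word we attach
\[
\chi_\bu=(\overline\chi_1\cdots\overline\chi_j)^*,\qquad z_\bu=\sum_{i=1}^j(\rho_i-1),\qquad m_\bu=X^{\re z_\bu}.
\]
The empty word has the trivial character, $z_\bu=0$ and $m_\bu=1$. Note that $|t^{z_\bu}|\le m_\bu$ for $t\ge X$. By Lemma \ref{lem3.1} and \eqref{3.1}, the sum over all words satisfies
\begin{equation}\label{3.5}
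\sum_\bu m_\bu\le\sum_{j\ge0}(1-\nu/8)^j\ll X^\eps.
\end{equation}
This ensures the absolute convergence of every series below.

Call $\bu$ \emph{low} if the conductor of $\chi_\bu$ is at most $R$ and $|\im z_\bu|\le R$. Let $\cU$ be the set of words all of whose initial segments, the word itself included, are low. Let $\cV$ be the set of words that are not low, but that arise by appending one member of $\cZ$ to a word in $\cU$. The operation of appending is then a bijection
\begin{equation}\label{3.6}
\cU\times\cZ\longrightarrow(\cU\setminus\{\emptyset\})\cup\cV,
\end{equation}
and the union on the right is disjoint. We define
\[
w(p)=(\log p)\sum_{\bu\in\cU}\chi_\bu(p)p^{z_\bu}.
\]

We first prove \eqref{3.3}, so that $q\le R^5$ and $X|\beta|\le R^5$. When $\chi$ is primitive with conductor at most $T$, and $X\le Y\le2X$, the explicit formula \cite[Chapters 17 and 19]{Dav} gives
\begin{equation}\label{3.7}
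\sum_{X<p\le Y}\chi(p)\log p=\int_X^Y\Bigl(E(\chi)-\sum_{\rho:\,(\chi,\rho)\in\cZ}t^{\rho-1}\Bigr)\dd t+O(X\cL^2/T).
\end{equation}
The higher prime powers have been absorbed in the error, as is permissible since $T\le X^{1/2}$. Let $\psi$ be a character modulo $q$, and let $\bu\in\cU$. The character $\chi=(\psi\chi_\bu)^*$ has conductor at most $R^6$, and agrees with $\psi\chi_\bu$ on the primes exceeding $X$. On $[X,2X]$, the function $t^{z_\bu}e(\beta t)$ has supremum and total variation $O(m_\bu R^5)$. Thus, on writing
\[
I_\bu=\int_X^{2X}t^{z_\bu}e(\beta t)\dd t,
\]
we deduce from \eqref{3.7} by partial summation that
\begin{equation}\label{3.8}
\sum_{X<p\le2X}(\log p)\psi(p)\chi_\bu(p)p^{z_\bu}e(\beta p)=E(\chi)I_\bu-\sum_\bv I_\bv+O(m_\bu X\cL^2R^{-5}).
\end{equation}
Here $\bv$ runs over the words obtained by appending to $\bu$ a member of $\cZ$ whose character is $\chi$. These are precisely the extensions of $\bu$ by one member of $\cZ$ for which $\chi_\bv=\overline\psi{}^*$. Likewise, $E(\chi)=1$ if and only if $\chi_\bu=\overline\psi{}^*$. Now sum \eqref{3.8} over $\bu\in\cU$. In view of \eqref{3.6}, each non-empty word in $\cU$ with character $\overline\psi{}^*$ occurs once with each sign. Hence, by \eqref{3.5},
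\begin{equation}\label{3.9}
\sum_{X<p\le2X}w(p)\psi(p)e(\beta p)=E(\psi)I_\emptyset-\sum_{\substack{\bv\in\cV\\ \chi_\bv=\overline\psi{}^*}}I_\bv+O(X^{1+\eps}R^{-5}).
\end{equation}

Let $G(\psi)$ denote the Gauss sum of $\psi$. One has $|G(\psi)|\le q^{1/2}$, and $G(\psi)=\mu(q)$ when $\psi$ is principal. Also
\[
e(ap/q)=\frac1{\varphi(q)}\sum_{\psi\bmod q}G(\overline\psi)\psi(ap)\qquad(p>X).
\]
A given $\bv\in\cV$ occurs in \eqref{3.9} for at most one $\psi$ modulo $q$, and only when the conductor $r_\bv$ of $\chi_\bv$ divides $q$. Consequently
\begin{equation}\label{3.10}
W(\alpha;X)-\frac{\mu(q)}{\varphi(q)}I_\emptyset\ll\sum_{\substack{\bv\in\cV\\ r_\bv|q}}\frac{q^{1/2}}{\varphi(q)}|I_\bv|+X^{1+\eps}R^{-5/2}.
\end{equation}
No word in this sum is low. If $r_\bv>R$, then $q>R$, and we use the trivial bound $|I_\bv|\le m_\bv X$. Otherwise $|\im z_\bv|>R$. In that case the phase $(\im z_\bv)\log t+2\pi\beta t$ has second derivative of absolute value at least $R/(4X^2)$ on $[X,2X]$. Since $t^{\re z_\bv}$ is monotonic, the second derivative test gives $I_\bv\ll m_\bv XR^{-1/2}$. In both cases the term indexed by $\bv$ in \eqref{3.10} is $O(m_\bv X^{1+\eps}R^{-1/2})$. Thus \eqref{3.3} follows from \eqref{3.5}.

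The main term in \eqref{3.3} is $O(X\cL q^{-1}(1+X|\beta|)^{-1})$, and so \eqref{3.4} holds when $h(\alpha;X)\le R^5$. Suppose then that $h(\alpha;X)>R^5$. Let $\bu\in\cU$, and let $r\le R$ be the conductor of $\chi_\bu$. For each integer $b$, the definition of the height shows that $h(\alpha;X)\le r\,h(\alpha+b/r;X)$, whence $h(\alpha+b/r;X)>R^4$. Since
\[
\chi_\bu(p)=\frac1{G(\overline\chi_\bu)}\sum_{b=1}^r\overline\chi_\bu(b)e(bp/r)\qquad\text{and}\qquad|G(\overline\chi_\bu)|=r^{1/2},
\]
it follows from Lemma \ref{lem2.1} that, uniformly for $X\le Y\le2X$,
\[
\sum_{X<p\le Y}(\log p)\chi_\bu(p)e(\alpha p)\ll R^{1/2}X\cL^4\bigl(R^{-2}+X^{-1/5}\bigr)\ll X\cL^4R^{-3/2}.
\]
The factor $p^{z_\bu}$ may be inserted by partial summation at the cost of a factor $O(m_\bu R)$. On summing over $\bu$ and using \eqref{3.5} once more, we find that $W(\alpha;X)\ll X^{1+\eps}R^{-1/2}$. This completes the proof of \eqref{3.4}.
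\end{proof}

\section{The upper bound for $H_1(k)$}
Both theorems rest on the following criterion.

\begin{lemma}\label{lem4.1}
Let $s\ge7$, and let $k_1\le\dots\le k_s$ be natural numbers. Put $\tau=\delta/2$ if $k_1=1$, and $\tau=2/(3k_2^3)$ if $k_1\ge2$. Suppose that
\begin{equation}\label{4.1}
k_7^{-1}+\dots+k_s^{-1}\ge2\log(1/\tau).
\end{equation}
Then every sufficiently large admissible integer is of the form $p_1^{k_1}+\dots+p_s^{k_s}$.
\end{lemma}

\begin{proof}
We first examine the singular series belonging to the five smallest exponents. Put
\[
S_i(q,a)=\sum_{\substack{x=1\\(x,q)=1}}^qe(ax^{k_i}/q),\qquad A(q,m)=\varphi(q)^{-5}\sum_{\substack{a=1\\(a,q)=1}}^qS_1(q,a)\cdots S_5(q,a)e(-am/q).
\]
When $(a,q)=1$, one has $S_i(q,a)\ll q^{1/2+\eps}$, and $S_i(q,a)=0$ if $q=p^j$ with $j>\gamma(k_i,p)$ (see \cite[Lemmata 8.3 and 8.5]{Hua}). Hence $A(q,m)\ll q^{-4/3}$ uniformly in $m$. Since $A(q,m)$ is multiplicative in $q$, orthogonality gives
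\[
\mathfrak S(m)=\sum_{q=1}^\infty A(q,m)=\prod_pp^{\gamma}\varphi(p^{\gamma})^{-5}\Omega(p^{\gamma},m),
\]
where $\gamma=\gamma(k_1,p)$, and $\Omega(q,m)$ counts the solutions of $x_1^{k_1}+\dots+x_5^{k_5}\equiv m\pmod q$ in reduced residues. The factor at $p$ is $1+O(p^{-4/3})$. There is therefore a number $P$, depending only on the exponents, such that the factors with $p>P$ have product at least $\frac12$ for every $m$. On putting $M=\prod_{p\le P}p^{\gamma(k_1,p)}$, we conclude that
\begin{equation}\label{4.2}
\mathfrak S(m)\ge\tfrac12M^{-4}\qquad\text{whenever $\Omega(M,m)\ge1$.}
\end{equation}

Now let $n$ be large and admissible, and fix reduced residues $x_1,\dots,x_s$ modulo $M$ with $x_1^{k_1}+\dots+x_s^{k_s}\equiv n\pmod M$. Write
\[
N=n/6,\qquad\cL=\log N,\qquad X_i=N^{1/k_i},\qquad\Pi=X_1\cdots X_5,\qquad h=h(\alpha;N).
\]
Let $\mathcal I_1$ and $\mathcal I_2$ consist respectively of the odd and the even indices $i$ with $6\le i\le s$. Since the exponents are non-decreasing, it follows from \eqref{4.1} that for $j=1,2$ one has $\sum_{i\in\mathcal I_j}k_i^{-1}\ge\log(1/\tau)$, and hence $\prod_{i\in\mathcal I_j}(1-1/k_i)\le\tau$. Let $\cB_j$ be the set of integers up to $N/4$ of the form $\sum_{i\in\mathcal I_j}p_i^{k_i}$ with $p_i\equiv x_i\pmod M$, and let $B_j$ be its cardinality. By Lemma \ref{lem2.4},
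\begin{equation}\label{4.3}
B_j\gg N^{1-\tau-\eps}.
\end{equation}
Put $F_j(\alpha)=\sum_{u\in\cB_j}e(\alpha u)$. For $1\le i\le5$ put $f_i(\alpha)=g_{k_i}(\alpha;X_i)$, except that when $k_1=1$ we take $f_1(\alpha)=\cL^{-1}W(\alpha;N)$. Finally, for measurable $\mathfrak B\subseteq[0,1)$, write
\[
r(\mathfrak B)=\int_{\mathfrak B}f_1(\alpha)\cdots f_5(\alpha)F_1(\alpha)F_2(\alpha)e(-n\alpha)\dd\alpha.
\]
By orthogonality, $r([0,1))$ is a sum of complex weights over certain solutions of
\[
p_1^{k_1}+\dots+p_5^{k_5}+u_1+u_2=n\qquad(u_1\in\cB_1,\ u_2\in\cB_2).
\]
It therefore suffices to show that $r([0,1))\ne0$.

Let $c$ be a number for which \eqref{2.3} holds with each of $k_1,\dots,k_5$, and put
\[
U=\cL^{20c+24},\qquad\eta=\min\{\delta/2,\,1/(5k_5^3)\}.
\]
Let $\mathfrak M$ be the union of the disjoint arcs $|\alpha-a/q|\le U/N$ with $1\le a\le q\le U$ and $(a,q)=1$. This set contains all points with $h\le U$, and on it one has $h\le2U^2$. Let $\mathfrak m$ be the set on which $h>N^\eta$, and let $\mathfrak n$ be the complement of $\mathfrak M\cup\mathfrak m$.

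We begin with $\mathfrak m$. For all $\alpha$ one has
\begin{equation}\label{4.4}
f_1(\alpha)f_2(\alpha)\ll X_1X_2N^\eps\bigl(h^{-1}+N^{-\tau}\bigr).
\end{equation}
When $k_1=1$ this follows from \eqref{3.4} and the trivial bound for $f_2$. When $k_1\ge2$ it follows by applying \eqref{2.2} to both factors. Next, since $\tau\le\frac12$, we see from Lemma \ref{lem2.3}, Parseval's identity and \eqref{4.3} that
\begin{equation}\label{4.5}
\int_0^1\bigl(h^{-1}+N^{-\tau}\bigr)|F_j(\alpha)|^2\dd\alpha\ll N^{\eps-1}\bigl(B_j^2+N^{1/2}B_j\bigr)+N^{-\tau}B_j\ll N^{2\eps-1}B_j^2.
\end{equation}
On $\mathfrak m$, the estimate \eqref{2.2} gives $f_3(\alpha)\ll X_3N^{\eps-\eta/2}$. We bound $f_4$ and $f_5$ trivially, and combine \eqref{4.4} and \eqref{4.5} by Schwarz's inequality to obtain
\begin{equation}\label{4.6}
r(\mathfrak m)\ll\Pi B_1B_2N^{-1-\eta/3}.
\end{equation}

On $\mathfrak n$ one has $U<h\le N^\eta$. Our choice of $\eta$ ensures, through \eqref{2.3} and \eqref{3.4}, that $f_i(\alpha)\ll X_i\cL^ch^{-9/20}$ there for $1\le i\le5$. The set on which $h\le Q$ has measure at most $2Q^2/N$. By dissecting dyadically and estimating $F_1$ and $F_2$ trivially, we therefore find that
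\begin{equation}\label{4.7}
r(\mathfrak n)\ll\Pi B_1B_2N^{-1}\cL^{5c}U^{-1/4}=\Pi B_1B_2N^{-1}\cL^{-6}.
\end{equation}

It remains to treat $\mathfrak M$. On the arc about $a/q$, the Siegel--Walfisz theorem and partial summation, or \eqref{3.3} in the case of the weighted sum, yield
\[
f_i(a/q+\beta)=\varphi(q)^{-1}S_i(q,a)v_i(\beta)+O\bigl(X_i\exp(-\cL^{1/3})\bigr),\qquad v_i(\beta)=\int_{\mathbb R}\Phi_i(y)e(\beta y)\dd y.
\]
Here $\Phi_i$ vanishes outside $[N,2^{k_i}N]$. On that interval it equals $y^{1/k_i-1}/\log y$, or $1/\cL$ in the case of the weighted sum, and so it is monotonic and of exact order $X_i/(N\cL)$ there. In particular $v_i(\beta)\ll X_i\cL^{-1}(1+N|\beta|)^{-1}$. We insert these approximations, and complete the sum over $q$ and the integral over $\beta$ by means of this bound and the estimate $A(q,m)\ll q^{-4/3}$. Thus, uniformly for all integers $m$,
\begin{equation}\label{4.8}
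\int_{\mathfrak M}f_1(\alpha)\cdots f_5(\alpha)e(-m\alpha)\dd\alpha=\mathfrak S(m)J(m)+O(\Pi N^{-1}\cL^{-6}),
\end{equation}
where, by Fourier inversion, $J$ is the convolution $\Phi_1*\dots*\Phi_5$.

Take $m=n-u_1-u_2$, with $u_1\in\cB_1$ and $u_2\in\cB_2$. Then $\frac{11}2N\le m\le6N$. Each $\Phi_i$ is non-negative, and is $\gg X_i/(N\cL)$ on $[N,2N]$, so that $J(m)\gg\Pi N^{-1}\cL^{-5}$. Also $m\equiv x_1^{k_1}+\dots+x_5^{k_5}\pmod M$, so that $\mathfrak S(m)\gg1$ by \eqref{4.2}. On summing \eqref{4.8} over $u_1$ and $u_2$, we conclude that
\[
\re r(\mathfrak M)\gg\Pi B_1B_2N^{-1}\cL^{-5}.
\]
Together with \eqref{4.6} and \eqref{4.7}, this shows that $r([0,1))\ne0$ when $n$ is large.
\end{proof}

\begin{proof}[The proof of Theorem \ref{th2}]
Take $C_0=2\log(2/\delta)+6$. In case (a), the first six reciprocals have sum at most $6$, so that $s\ge7$ and \eqref{4.1} holds. In case (b), they have sum at most $3$, so that again $s\ge7$, and
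\[
k_7^{-1}+\dots+k_s^{-1}\ge6\log k_2+1>2\log(3k_2^3/2).
\]
In both cases the conclusion follows from Lemma \ref{lem4.1}.
\end{proof}

\begin{proof}[The proof of Theorem \ref{th1}]
Let $s\ge C_0k$, and suppose that $(n-s,K(k))=1$. We check that $n$ is admissible for the $s+1$ exponents $1,k,\dots,k$. By the Chinese remainder theorem, it is enough to find, for each prime $p$, integers $x_1,\dots,x_s$ not divisible by $p$ such that $p\nmid n-x_1^k-\dots-x_s^k$. If $(p-1)|k$, then $p\nmid n-s$, and we take every $x_i$ equal to $1$. Otherwise $x^k$ assumes at least two non-zero values modulo $p$, and we take $x_2=\dots=x_s=1$ and choose $x_1$ suitably. Theorem \ref{th2}(a) now shows that \eqref{1.1} is soluble when $n$ is large. In particular,
\[
H_1(k)\le\lceil C_0k\rceil.
\]

To remove the congruence condition, we use Iwaniec's theorem \cite{Iwa} that a run of consecutive integers, each divisible by one of $r$ given primes, has length $O(r^2\log^2(2r))$, with an absolute implied constant. The number of prime factors of $K(k)$ does not exceed the number of divisors of $k$, which is at most an absolute constant multiple of $k^{1/3}$. Hence there is an absolute constant $C_1$ such that, for every integer $m$, some $s$ with $C_0k\le s\le C_1k$ satisfies $(m-s,K(k))=1$. By the previous paragraph, every large integer $m$ is therefore the sum of a prime and at most $C_1k$ $k$-th powers of primes.

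Finally, let $0<\kappa\le1$. When $x$ is large, Ingham's theorem \cite{Ing} supplies a prime $p$ with $x-2x^{2/3}<p\le x-x^{2/3}$. With $x=n^{1/k}$, this gives $n-p^k\asymp n^{1-1/(3k)}$. We perform this subtraction $\lfloor3k\log(1/\kappa)\rfloor+1$ times in succession. The remainder $m$ then satisfies $m\asymp n^{\kappa'}$ for some fixed $\kappa'$ with $0<\kappa'<\kappa$. Thus, when $n$ is large, so is $m$, and $m\le n^\kappa$. On representing $m$ as above, we express $n$ as the sum of a prime not exceeding $n^\kappa$ and at most
\[
C_1k+3k\log(1/\kappa)+1
\]
$k$-th powers of primes. Both assertions of the theorem follow for a suitable absolute constant $C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bom} E. Bombieri, \emph{Le grand crible dans la th\'eorie analytique des nombres}, 2nd ed., Ast\'erisque \textbf{18}, 1987.

\bibitem{Bru} J. Br\"udern, \emph{A problem in additive number theory}, Math. Proc. Cambridge Philos. Soc. \textbf{103} (1988), 27--33.

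\bibitem{BW} J. Br\"udern and T. D. Wooley, \emph{Partitio Numerorum: sums of a prime and a number of $k$-th powers}, arXiv:2211.10387.

\bibitem{CD} S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, arXiv:2611.29821.

\bibitem{Dav} H. Davenport, \emph{Multiplicative number theory}, 3rd ed., Springer, New York, 2000.

\bibitem{Dvs} M. Davidson, \emph{Linear bounds and restricted moments in Waring's problem}, arXiv:2611.38306.

\bibitem{Gal} P. X. Gallagher, \emph{A large sieve density estimate near $\sigma=1$}, Invent. Math. \textbf{11} (1970), 329--339.

\bibitem{Gre} B. Green, \emph{On S\'ark\"ozy's theorem for shifted primes}, J. Amer. Math. Soc. \textbf{37} (2024), 1121--1201.

\bibitem{Hua} L. K. Hua, \emph{Additive theory of prime numbers}, American Mathematical Society, Providence, RI, 1965.

\bibitem{Ing} A. E. Ingham, \emph{On the difference between consecutive primes}, Quart. J. Math. Oxford \textbf{8} (1937), 255--266.

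\bibitem{Iwa} H. Iwaniec, \emph{On the problem of Jacobsthal}, Demonstratio Math. \textbf{11} (1978), 225--231.

\bibitem{Kum} A. V. Kumchev, \emph{On Weyl sums over primes and almost primes}, Michigan Math. J. \textbf{54} (2006), 243--268.

\bibitem{KW16} A. V. Kumchev and T. D. Wooley, \emph{On the Waring--Goldbach problem for eighth and higher powers}, J. London Math. Soc. (2) \textbf{93} (2016), 811--824.

\bibitem{KW17} A. V. Kumchev and T. D. Wooley, \emph{On the Waring--Goldbach problem for seventh and higher powers}, Monatsh. Math. \textbf{183} (2017), 303--310; arXiv:1602.08592.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{The exceptional set in Goldbach's problem}, Acta Arith. \textbf{27} (1975), 353--370.

\bibitem{Sco} E. J. Scourfield, \emph{A generalization of Waring's problem}, J. London Math. Soc. \textbf{35} (1960), 98--116.

\bibitem{Tha} K. Thanigasalam, \emph{A generalization of Waring's problem for prime powers}, Proc. London Math. Soc. (3) \textbf{16} (1966), 193--212.

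\bibitem{Vau} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge University Press, Cambridge, 1997.

\end{thebibliography}

\end{document}
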